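# Universality of the largest eigenvalue at the scale of a single summand

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a sum of independent $d\times d$ Hermitian random matrices whose centered summands have norm at most $R$. Let $G$ be the Gaussian matrix with the same mean and covariance. The known general comparisons between the largest eigenvalues of $X$ and $G$ contain an error term of order $R^{1/3}\sigma^{2/3}$ or $(R\sigma)^{1/2}$, where $\sigma^2$ is the matrix variance. We show that no such term is needed. The error is at most $R+\sigma_*$ times a power of $\log d$, where $\sigma_*^2$ is the weak variance. This is optimal up to the logarithmic factor. The proof compares $X$ with two multiplier-bootstrap copies of itself.

## 1. The problem and the result

Let $d\ge2$ and $\ell=\log(2d)$. Write $\lambda(\cdot)$ for the largest eigenvalue and $\|\cdot\|$ for the operator norm. The letters $C,c$ denote positive universal constants. Consider
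$$X=A+\sum_{i=1}^nZ_i ,$$
where $A$ is a deterministic Hermitian matrix and the $Z_i$ are independent, centered and Hermitian, with $\|Z_i\|\le R$. Let $G$ be the Gaussian Hermitian matrix whose entries have the same means and covariances as those of $X$. Put
$$\sigma^2=\Big\|\sum_i\mathbb EZ_i^2\Big\|,\qquad \sigma_*^2=\sup_{|v|=1}\sum_i\mathbb E\langle v,Z_iv\rangle^2 .$$
The parameter $\sigma$ measures the width of the spectrum of $X-A$. In typical applications, $R$ and $\sigma_*$ are much smaller than $\sigma$.

### Previous results

Brailovskaya and van Handel [2, Cor. 2.7] proved the universality principle
$$|\mathbb E\lambda(X)-\mathbb E\lambda(G)|\le C\big(\sigma_*\ell^{1/2}+R^{1/3}\sigma^{2/3}\ell^{2/3}+R\ell\big).\tag{1}$$
Tropp [3, Thm. 1.1] improved one direction to
$$\mathbb E\lambda(X)-\mathbb E\lambda(G)\le C\big(\sigma_*\ell^{1/2}+(R\phi\ell)^{1/2}+R\ell\big),\qquad \phi=\mathbb E\lambda(G-A).\tag{2}$$
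Here $c\sigma-\sigma_*\le\phi\le\sigma\sqrt{2\ell}$. Both papers also give tail bounds. To my knowledge these are the best general results.

The middle terms of (1) and (2) grow with the width of the spectrum, and they overestimate the error for Wigner and sample covariance matrices (see the examples in [3, §1]). These papers leave open whether such a term is needed for general sums. We show that it is not.

### New result

**Theorem 1.** For every $X$ as above,
$$-C(R+\sigma_*)\,\ell^6\ \le\ \mathbb E\lambda(X)-\mathbb E\lambda(G)\ \le\ C(R+\sigma_*)\,\ell^4.\tag{3}$$
Moreover, for all $t\ge0$,
$$\mathbb P\big(|\lambda(X)-\mathbb E\lambda(X)|>C(R+\sigma_*)(\ell^3+t)\big)\le e^{-t}.\tag{4}$$
In particular, $\mathbb E|\lambda(X)-\mathbb E\lambda(G)|\le C(R+\sigma_*)\ell^6$.

Changing signs gives the same result for the smallest eigenvalue. Hermitian dilation gives it for the norm of a rectangular sum.

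**Sharpness.** The last bound is optimal up to logarithms.

- The term $\sigma_*$ is needed already when the $Z_i$ are independent signs times the identity.
- For the term $R$, take $A=0$ and $Z_i=x_ix_i^\top-I$ with $x_i$ uniform on $\{\pm1\}^d$, and let $d/n\to\rho\in(0,1)$. Then $R=d-1$, $\sigma_*\le\sqrt{2n}=o(R)$ and $\sigma/R\to\rho^{-1/2}$. We have $\lambda(X)/n\to2\sqrt\rho+\rho$ by [4], whereas $\mathbb E\lambda(G)/n\to2\sqrt\rho$. The discrepancy is thus $(1+o(1))R$, however large the ratio $\sigma/R$ is.

I do not claim that the powers of $\ell$ are optimal. Bounds (1) and (2) have smaller powers, so they remain better when their middle terms are within logarithmic factors of $R+\sigma_*$. Also, (2) needs only a one-sided bound on the summands, and [2] treats interior spectral edges, which we do not.

The table shows two typical gains, with logarithms omitted. The first row concerns isotropic vectors with $|x|^2\le Cd$ and bounded fourth moments of one-dimensional marginals.

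| Model | Error in (1) | Error in (2) | Error in (3) |
|---|---|---|---|
| Sample covariance, $d\le n\le d^2$ | $(d/n)^{2/3}$ | $(d/n)^{3/4}$ | $d/n$ |
| Cayley graph of $\mathrm{SL}_2(\mathbb F_p)$, $n\le p$ random generators | $n^{1/3}$ | $n^{1/4}$ | $1$ |

**Corollary 2 (random Cayley graphs).** Let $\Gamma$ be a group of order $N$ whose nontrivial irreducible representations have dimension at least $D\ge2$. Form the $2n$-regular Cayley multigraph given by $n$ independent uniform elements and their inverses. With probability at least $1-1/N$, every nontrivial eigenvalue has modulus at most
$$2\sqrt{2n}+C\big(1+\sqrt{n/D}\big)\log^4(2N).$$

For $n\le D$, these graphs are therefore Ramanujan up to an additive polylogarithmic term.

**Corollary 3 (multiplier bootstrap).** Let $X^\circ=A+\sum_iw_iZ_i$, where the real multipliers $w_i$ are independent of each other and of the data, $\mathbb Ew_i^2=1$ and $|w_i|\le B$. Then
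$$\mathbb E\big|\lambda(X)-\mathbb E[\lambda(X^\circ)\mid Z_1,\dots,Z_n]\big|\le C(BR+\sigma_*)\ell^6 .$$

### Method and credit

As in the multiplier bootstrap studied by Spokoiny and Zhilova [1], reweighting the summands by independent multipliers reproduces the covariance, so the original and the bootstrap sums can be linked through a Gaussian. We use such reweighting as a proof device.

The quadratic form of $X$ turns out to be an exact convex combination of compressions of two bootstrap copies. One has summands half as large, and the other has summands twice as large (Section 5). This yields a recursion over scales, provided the compression does not concentrate on rare events. We rule that out using a further family of sparse multipliers and complex analysis in their sparsity parameter.

Several ideas are borrowed.

- The role of the third moment of a multiplier is classical [5], as is the reweighting of Hoeffding components [6].
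- Lemma 8 is a form of the creation–annihilation–preservation decomposition of quantum probability. Fock-space methods for matrix concentration are developed in [7].
- Our use of polynomial inequalities in an interpolation parameter is inspired by [8].
- Thinning of summands is used in recent central limit theorems over rectangles [9, 10], which concern the commutative case.
- Estimate (8) is of the type used for matrix restricted isometries [11]. We prove it by matrix multiplicative weights [12].

## 2. Normalization

Let $\mathbb H$ be the real space of Hermitian matrices and $|\cdot|$ the Hilbert–Schmidt norm. For a random matrix or scalar $F$, put $\|F\|_q=(\mathbb E|F|^q)^{1/q}$.

The case $\sigma_*=0$ is trivial, so scale to $\sigma_*=1$. Let $S=X-A$. By the spectral theorem, $\|\operatorname{tr}(HS)\|_2$ is at most the trace norm of $H\in\mathbb H$. The standard orthonormal basis of $\mathbb H$ consists of matrices of trace norm at most $\sqrt2$. Hence
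$$\sum_i\mathbb E|Z_i|^2=\mathbb E|S|^2\le2d^2.\tag{5}$$

In proving (3) we may assume $\lambda(A)=0$ and $\|A\|\le d^2$. The first is a shift. For the second, let $A'$ be obtained by raising all eigenvalues of $A$ below $-d^2$ to $-d^2$. If a unit vector $v$ has a component of length $y$ in the affected eigenspaces, then, since $\lambda(A+S)\ge-\|S\|$,
$$\langle v,(A'+S)v\rangle\le\lambda(A+S)+4\|S\|y-d^2y^2 .$$
Thus $0\le\lambda(A'+S)-\lambda(A+S)\le4\|S\|^2/d^2$. By (5), each expectation in (3) changes by at most $8$.

An **$r$-model** is a random matrix $W=A+\sum_iW_i$ with the same covariance as $X$, whose finitely many summands are independent, centered, Hermitian and bounded in norm by $r$. Write $m(W)=\mathbb E\lambda(W)$ and $g=\mathbb E\lambda(G)$. Inequality (5) holds for every model. With Jensen's inequality it gives
$$0\le m(W)\le2d,\qquad 0\le g\le 2d,\qquad \mathbb E\lambda(-W)\le2d^2.\tag{6}$$

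We also need a crude form of universality:
$$|m(W)-g|\le C\quad\text{for every $r$-model with } r\le d^{-5}.\tag{7}$$
To see this, let $f(x)=\mathbb E\lambda(x+\gamma/d)$, with $\gamma$ standard Gaussian in $\mathbb H$. Since $\lambda$ is $1$-Lipschitz for $|\cdot|$, we have $|f-\lambda|\le1$, and the third derivatives of $f$ in unit directions are at most $Cd^2$. Lindeberg replacement gives
$$|\mathbb Ef(W)-\mathbb Ef(G)|\le Cd^2\sum_i\mathbb E|W_i|^3\le Cd^{9/2}r,$$
which proves (7).

## 3. Concentration

The following proposition holds for arbitrary $A$, and so proves (4).

**Proposition 4.** If $W$ is an $r$-model and $b\ge r+1$, then for all $t\ge0$,
$$\mathbb P\big(|\lambda(W)-m(W)|>Cb(\ell^3+t)\big)\le e^{-t}.$$

*Proof.* Let $Q=\sup_{|v|=1}\sum_i\langle v,W_iv\rangle^2$. We first show that
$$\mathbb EQ\le Cb^2\ell^3.\tag{8}$$

For $\theta\in[b/d,b]$ let $\mathcal N_\theta=\sup_{|v|=1}\#\{i:|\langle v,W_iv\rangle|>2\theta\}$. Fix the summands and a unit vector $v$. Write $\rho_H=e^H/\operatorname{tr}e^H$ and start from $H=0$. While some $i$ satisfies
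$$|\langle v,W_iv\rangle|>2\theta\quad\text{and}\quad|\operatorname{tr}(\rho_HW_i)|\le\theta,$$
add $\pm\theta b^{-2}W_i$ to $H$, with the sign of $\langle v,W_iv\rangle$.

The potential $\log\operatorname{tr}e^H-\langle v,Hv\rangle$ is nonnegative and starts at $\log d$. Its second derivative in the direction $W_i$ is at most $\|W_i\|^2\le b^2$. Each step therefore lowers it by at least $\theta^2/(2b^2)$. So the procedure stops within $N=\lceil2b^2\ell/\theta^2\rceil$ steps.

The final matrix is $H=\theta b^{-2}\sum_{i\in B}n_iW_i$. Here $|B|\le N$, the $n_i$ are integers in $[-N,N]$, and $\|W_i\|>2\theta$ for $i\in B$. By the stopping rule,
$$\#\{i:|\langle v,W_iv\rangle|>2\theta\}\le N+\#\{i\notin B:|\operatorname{tr}(\rho_HW_i)|>\theta\}.$$

Now fix $B$ and $(n_i)$, and condition on $(W_i)_{i\in B}$. The last count is a sum of independent indicators with total mean at most $\theta^{-2}$, because $\sigma_*=1$. Also, $\sum_i\mathbb P(\|W_i\|>2\theta)\le d^4$ by (5). Summing over $B$ and $(n_i)$ gives
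$$\mathbb Ee^{\mathcal N_\theta}\le e^N(2N+1)^N(1+d^4)^Ne^{2/\theta^2}.$$
Since $N\le Cd^2\ell$, it follows that $\theta^2\,\mathbb E\mathcal N_\theta\le Cb^2\ell^2$.

Let $h(x)=\min(x^2,16b^2/d^2)$. Summing over the at most $C\ell$ values $\theta=2^{-j}b$ in $[b/d,b]$, we have
$$Q\le\sup_v\sum_ih(\langle v,W_iv\rangle)+16\sum_\theta\theta^2\mathcal N_\theta .$$
The function $h$ is $8b/d$-Lipschitz. By symmetrization and contraction, with independent signs $\varepsilon_i$, the first term has mean at most $1+C(b/d)\,\mathbb E\|\sum_i\varepsilon_iW_i\|\le Cb$. This proves (8).

Deleting one summand lowers $Q$ by an amount in $[0,b^2]$, and these amounts sum to at most $Q$. The inequality for self-bounding functions [13, Thm. 6.12] therefore gives $\log\mathbb Ee^{Q/b^2}\le(e-1)\mathbb EQ/b^2$. Hence $\|Q\|_q\le Cb^2(\ell^3+q)$.

Let $F=\lambda(W)$, and let $F_i'$ be its value when $W_i$ is replaced by an independent copy $W_i'$. If $v$ is a top eigenvector of $W$, then $F-F_i'\le\langle v,(W_i-W_i')v\rangle\le2b$. Consequently
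$$V^+:=\sum_i\mathbb E'(F-F_i')_+^2\le Q+1,$$
where $\mathbb E'$ integrates over the copies. When $F-F_i'\le2b$ for all $i$, [14, Thms. 2 and 4] give, for integers $q\ge2$,
$$\|F-\mathbb EF\|_q\le C\sqrt{q\|V^+\|_{q/2}}+Cqb .$$
The right side is at most $Cb(\ell^3+q)$. Markov's inequality finishes the proof. ∎

Apply the proposition to $W$ and $-W$. There is a universal $C_0\ge1$ such that, for every $r$-model and every $b\ge r+1$,
$$\max_\pm|\lambda(\pm W)-\mathbb E\lambda(\pm W)|\le C_0b(\ell^3+\mathcal E),\tag{9}$$
where $\mathcal E\ge0$ is a random variable with $\mathbb P(\mathcal E>t)\le e^{-t}$.

## 4. Three lemmas on polynomials

### A test polynomial

Given $b\ge1$ and $x_0\le2d$, set
$$k=2d,\quad L=k^2b\ell,\quad p(x)=T_k\Big(1+\frac{x-x_0}L\Big),\quad \omega(y)=k\operatorname{arcosh}\Big(1+\frac yL\Big),$$
where $T_k$ is the Chebyshev polynomial.

At distance $y\ge0$ from the interval $[x_0-2L,x_0]$ we have $|p|\le e^{\omega(y)}$. Also $p(x_0+y)\ge\frac12e^{\omega(y)}$. The function $\omega$ is increasing and concave with $\omega(0)=0$, hence subadditive. It satisfies
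$$\omega(y)\le\sqrt{\frac{2y}{b\ell}}\quad(y\ge0),\qquad \omega(y)\ge\sqrt{\frac y{b\ell}}\quad(0\le y\le L).\tag{10}$$
Since $L\ge4d^2$, we also have
$$x_0-2L\le-2d^2-L.\tag{11}$$

Let $\chi(t)=\min\{t/\ell,\ k\log(2t)\}$. Splitting the integral at $k^2$ shows that $\int_1^\infty\chi(t)t^{-2}dt\le C$.

**Lemma 5.** Let $t\ge1$ and $h\ge0$, and let $W$ be an $r$-model with $r+1\le tb$. Then
$$\log\Big\|\sup_{x\in\mathbb H,\ \|x-W\|\le h}|p(x)|\Big\|_8\le\omega\big((m(W)-x_0)_++h+C_0tb\ell^3\big)+C\ell+C\chi(t).$$

*Proof.* Use (6), (11), and (9) with $tb$ in place of $b$. All eigenvalues of such an $x$ lie within distance $(m(W)-x_0)_++h+C_0tb(\ell^3+\mathcal E)$ of $[x_0-2L,x_0]$. Passing to the Hilbert–Schmidt norm costs a factor $\sqrt d$.

By subadditivity, it remains to bound $\omega(C_0tb\mathcal E)$. By (10), it is at most $\mathcal E/16+8C_0t/\ell$. Since $\operatorname{arcosh}(1+u)\le\log(2+2u)$, it is also at most $\mathcal E/16+k\log(32C_0t)$. Finally, $\|e^{\mathcal E/16}\|_8\le2$. ∎

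### High-order coefficients

**Lemma 6.** Let $\Psi(\kappa,s)=\sum_q\kappa^qP_q(s)$ be a polynomial with values in a complex Hilbert space, with $\deg P_q\le q$. Suppose that
$$\|\Psi(\kappa,s)\|\le e^{\varphi(|\kappa|)}\qquad\text{for real }|\kappa|\ge1\text{ and }s\in[0,1],$$
where $\varphi\ge0$ is nondecreasing. Put $I=\int_1^\infty\varphi(t)t^{-2}dt$ and write $\Psi(1,s)=\sum_j\Psi_js^j$. Then $\|\Psi_j\|\le2^{1-j}e^{CI}$.

*Proof.* Fix $s\in[0,1]$ and a unit vector $e$. Let $u(\kappa)=\langle e,\Psi(\kappa,s)\rangle$, a polynomial of some degree $N$.

The map $\kappa(z)=2z/(1+z^2)$ sends the open unit disc onto the complement in $\mathbb C$ of the real rays $|\kappa|\ge1$. On the boundary, $\kappa(e^{i\theta})=1/\cos\theta$. The function $(1+z^2)^Nu(\kappa(z))$ is a polynomial, and $\log|1+z^2|$ equals its own Poisson integral. By subharmonicity, $\log|u(\kappa(z))|$ is at most the Poisson integral of $\varphi(1/|\cos\theta|)$.

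If $|\kappa(z)|\le22$, then $z$ is at distance at least $c$ from the arcs where $|\cos\theta|\le1/44$. The Poisson kernel is therefore bounded on those arcs. By continuity, for all complex $|\kappa|\le22$,
$$\log|u(\kappa)|\le\varphi(44)+C\int_{44}^\infty\varphi(t)t^{-2}dt\le CI .$$
Cauchy's estimate gives $\|P_q(s)\|\le22^{-q}e^{CI}$ on $[0,1]$.

By Bernstein's growth inequality, a polynomial of degree at most $q$ that is bounded by $1$ on $[0,1]$ is bounded by $(5+\sqrt{26})^q\le11^q$ on the disc $|s|\le2$. Hence $\|\Psi(1,s)\|\le2e^{CI}$ on that disc. Apply Cauchy's estimate in $s$. ∎

### Low-order coefficients

**Lemma 7.** Let $f$ be a scalar- or matrix-valued polynomial of degree at most $2k$ on $\mathbb H$. Let $y=A+\sum_iy_i$ with $\|y_i\|\le b$. Let $\nu_i$ be finite signed measures on $\{\|z\|\le b\}$ that annihilate affine functions. Put $\tau_i=b^{-2}\int\|z\|^2d|\nu_i|$ and $\tau=\sum_i\tau_i$. Then
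$$\bigg|\sum_{|B|=j}\int f\Big(A+\sum_{i\notin B}y_i+\sum_{i\in B}z_i\Big)\prod_{i\in B}\nu_i(dz_i)\bigg|\le\frac{(8k^4\tau)^j}{j!}\sup_{\|x-y\|\le2jb}|f(x)| .$$

*Proof.* Suppose a polynomial $h$ of degree at most $2k$ is bounded by $1$ on the ball $\{\|z\|\le b\}$. Apply Markov's polynomial inequality twice on the diameter through $z$. This gives
$$|h(z)-h(0)-h'(0)z|\le8k^4\|z\|^2/b^2,$$
so $|\int h\,d\nu_i|\le8k^4\tau_i$. Apply this successively in each variable $z_i$, $i\in B$. Then use $\sum_{|B|=j}\prod_{i\in B}\tau_i\le\tau^j/j!$. ∎

## 5. Multipliers

### Two bootstrap copies

Let $W=A+\sum_iW_i$ be an $r$-model. For each $i$, take copies $W_{i1},\dots,W_{i4}$ of $W_i$ and a multiplier vector $w_i\in\mathbb R^4$, all independent. Put
$$Y_i=\sum_{l=1}^4w_{il}W_{il},\qquad Y=A+\sum_iY_i .$$
We use two choices of multipliers.

- **Averaging.** Take $w_i=(\frac12,\frac12,\frac12,\frac12)$, and call the result $Y^-$.
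- **Thinning.** Take $w_i=(2,0,0,0)$ with probability $\frac14$ and $w_i=0$ otherwise, and call the result $Y^+$.

In both cases $\sum_l\mathbb Ew_{il}^2=1$. So $Y_i$ has the covariance of $W_i$, and $Y$ is a $2r$-model with summands $Y_i$. Moreover, $Y^-$ is an $r/2$-model with summands $W_{il}/2$. The third moment $\mu=\sum_l\mathbb Ew_{il}^3$ equals $\frac12$ for averaging and $2$ for thinning.

For $f\in L^2(\operatorname{Law}W_i)$ define
$$J_if=\mathbb Ef(W_i)+\sum_lw_{il}\big(f(W_{il})-\mathbb Ef(W_i)\big).$$
This is an isometry into the $L^2$ space of $(w_i,W_{i1},\dots,W_{i4})$. For affine $f$ it satisfies $J_if=f(Y_i)$. The tensor product $J=\bigotimes_iJ_i$ is also an isometry, and we let it act entrywise on matrix-valued functions. Denote its two versions by $J^\pm$.

**Lemma 8.** For every square-integrable matrix-valued function $\psi$ of $(W_i)_i$,
$$\mathbb E\operatorname{tr}\psi^*W\psi=\tfrac23\,\mathbb E\operatorname{tr}(J^-\psi)^*Y^-(J^-\psi)+\tfrac13\,\mathbb E\operatorname{tr}(J^+\psi)^*Y^+(J^+\psi).$$

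*Proof.* Let $f,h$ be scalar functions of $W_i$ with centered parts $f_0,h_0$. By independence,
$$\mathbb E\big[\overline{J_if}\;Y_i\;J_ih\big]=\overline{\mathbb Ef}\;\mathbb E[W_ih_0]+\mathbb E[\bar f_0W_i]\;\mathbb Eh+\mu\,\mathbb E[\bar f_0W_ih_0].$$
With $\mu=1$, the right side equals $\mathbb E[\bar fW_ih]$. Since $\frac23\cdot\frac12+\frac13\cdot2=1$, we obtain the operator identity
$$W_i=\tfrac23(J_i^-)^*Y_i^-J_i^-+\tfrac13(J_i^+)^*Y_i^+J_i^+,$$
in which the random matrices act by multiplication. Tensor with the other isometries, sum over $i$, and add $A$. ∎

### A polynomial family of sparse multipliers

For real $|\kappa|\ge1$, let $\xi^\kappa$ be an independent multiplier equal to $\kappa$ with probability $\kappa^{-2}$ and to $0$ otherwise. Multiplying a centered matrix by $\xi^\kappa$ preserves its mean and covariance.

For a bounded centered random $Z\in\mathbb H$ and a polynomial $f$ on $\mathbb H$, define
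$$M_Z^\kappa f=f(0)+\kappa^{-2}\big(\mathbb Ef(\kappa Z)-f(0)\big)+\kappa^{-1}\big(f(\kappa Z)-\mathbb Ef(\kappa Z)\big).$$
These maps have three properties.

**(M1)** $M_Z^1f=f(Z)$.

**(M2)** For real $|\kappa|\ge1$, we have $\mathbb EM_Z^\kappa f=\mathbb Ef(\xi^\kappa Z)$ and $\|M_Z^\kappa f\|_2\le\|f(\xi^\kappa Z)\|_2$. The inequality holds because
$$\operatorname{Var}M_Z^\kappa f=\kappa^{-2}\operatorname{Var}f(\kappa Z)=\mathbb E\operatorname{Var}\big(f(\xi^\kappa Z)\mid\xi^\kappa\big)\le\operatorname{Var}f(\xi^\kappa Z).$$

**(M3)** $M_Z^\kappa f$ is a polynomial in $\kappa$. For affine $f$ it equals $f(Z)$. For $f$ homogeneous of degree $q\ge2$ it equals
$$\kappa^{q-2}\,\mathbb Ef(Z)+\kappa^{q-1}\big(f(Z)-\mathbb Ef(Z)\big).$$

## 6. The upper bound

Let $U(r)$ be the supremum of $(m(W)-g)_+$ over all $r$-models, and set
$$\Lambda=\max\Big\{\ell^4,\ \sup_{r>0}\frac{U(r)}{r+1}\Big\},\qquad\alpha=\sqrt{\Lambda/\ell}\ \ge\ \ell .$$
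By (6), $\Lambda$ is finite. We must show that $\Lambda\le C\ell^4$.

**Proposition 9.** Every $r$-model $W$ with $m(W)\ge g$ satisfies
$$m(W)\le\tfrac23m(Y^-)+\tfrac13m(Y^+)+C(r+1)(\ell^3+\alpha\ell).$$

*Proof.* Let $b=2r+1$ and $\eta=Kb\ell^3$, where the universal constant $K\ge2C_0$ is fixed in Step 1. If $\eta>2d$, the claim follows from (6). So assume $\eta\le2d$. Take the test polynomial with $x_0=m(W)-2\eta$, and put $\psi=p(W)$.

**Step 1: $\psi$ is a good trial vector.** By (9), $\lambda(W)\ge x_0+\eta$ with probability at least $\frac12$. By (10),
$$\|\psi\|_2^2\ge\tfrac18e^{2\omega(\eta)}\ge\tfrac18(2d)^{2\sqrt K}.$$
We have $C_0b\ell^3\le\eta\le L\le8d^3$. By (6), (9) and (11), every eigenvalue of $W$ is at least $x_0-2L-C_0b\mathcal E$. Therefore
$$\mathbb E\operatorname{tr}\big[(x_0-W)_+\,p(W)^2\big]\le d\,\mathbb E\big[(2L+C_0b\mathcal E)e^{2\omega(C_0b\mathcal E)}\big]\le Cd^4,$$
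with $C$ independent of $K$. Fix $K$ so large that $\frac18(2d)^{2\sqrt K}\ge\max(1,Cd^4)$ for all $d\ge2$. Then
$$\|\psi\|_2\ge1,\qquad\mathbb E\operatorname{tr}\psi^*W\psi\ge(x_0-1)\|\psi\|_2^2.\tag{12}$$

In Steps 2–4, $(Y,J)$ denotes either bootstrap copy.

**Step 2: a path from $p(Y)$ to $J\psi$.** Let $F(z_1,z_2,\dots)=p(A+\sum_iz_i)$. Its entries are finite sums of products of polynomials in the separate variables. We may thus define
$$\Psi(\kappa,s)=\bigotimes_i\Big((1-s)M_{Y_i}^\kappa+sJ_iM_{W_i}^\kappa\Big)F ,$$
with values in the $L^2$ space of matrix-valued functions of the bootstrap variables. By (M1), $\Psi(1,1)=J\psi$.

The difference $J_iM_{W_i}^\kappa-M_{Y_i}^\kappa$ vanishes at $\kappa=0$. For affine functions this follows from $J_if=f(Y_i)$. In degree two it follows from (M3) and the equality of covariances. In higher degrees it is immediate from (M3). Hence $\Psi$ is a polynomial in $\kappa$ and $s\kappa$, as Lemma 6 requires.

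Let $\kappa$ be real with $t=|\kappa|\ge1$, and let $s\in[0,1]$. Expand the tensor product as a convex combination over subsets $B$. Tensor products of Hilbert-space contractions are contractions, so (M2) gives
$$\|\Psi(\kappa,s)\|_2\le\max_B\|p(V_B)\|_2,\qquad V_B=A+\sum_{i\in B}\xi_i^\kappa W_i+\sum_{i\notin B}\xi_i^\kappa Y_i ,$$
where the summands of $V_B$ are independent. Each $V_B$ is a $2tr$-model, and $2tr+1\le tb$. The definition of $\Lambda$ and the assumption $m(W)\ge g$ give
$$m(V_B)-x_0\le\Lambda tb+2\eta\le C\Lambda tb.$$
By Lemma 5 and (10), we may take $\varphi(t)=C\alpha\sqrt t+C\chi(t)$ in Lemma 6. We conclude that
$$J\psi=\sum_j\Psi_j,\qquad\|\Psi_j\|_2\le2^{-j}e^{C\alpha}.\tag{13}$$

**Step 3: fourth moments of the coefficients.** By (M1), $\Psi_j$ is exactly the sum in Lemma 7, with $f=p$, $y_i=Y_i$ and the random measures
$$\nu_i=\Big(1-\sum_lw_{il}\Big)\operatorname{Law}(W_i)+\sum_lw_{il}\,\delta_{W_{il}}-\delta_{Y_i}.$$
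These are supported in $\{\|z\|\le b\}$ and annihilate affine functions.

The corresponding $\tau_i$ are independent, with $\tau_i\le C$ and $\mathbb E\tau_i\le C\,\mathbb E|W_i|^2$. By (5), $\mathbb Ee^{8\tau/d^2}\le C$. Also $\tau^j/j!\le d^{2j}e^{\tau/d^2}$. Lemma 7, Hölder's inequality and Lemma 5 now give
$$\|\Psi_j\|_4\le C(8k^4d^2)^j\Big\|\sup_{\|x-Y\|\le2jb}|p(x)|\Big\|_8\le e^{C_1(j\ell+\alpha)}\tag{14}$$
for a universal $C_1\ge1$.

**Step 4: $J\psi$ avoids rare events.** Let $\mathcal E$ now be the variable in (9) for the model $Y$. Given $u\ge0$, let $N=\lfloor u/(8C_1\ell)\rfloor$. Use Hölder's inequality and (14) for $j\le N$, and use (13) for $j>N$. This gives
$$\|1_{\{\mathcal E>u\}}J\psi\|_2\le e^{-u/4}\sum_{j\le N}e^{C_1(j\ell+\alpha)}+2^{-N}e^{C\alpha}\le e^{C\alpha-cu/\ell}.$$

Recall that $\|J\psi\|_2=\|\psi\|_2\ge1$. Under the probability density $|J\psi|^2/\|\psi\|_2^2$, the event $\{\mathcal E>u\}$ therefore has probability at most $\min\{1,e^{C\alpha-cu/\ell}\}$. So $\mathcal E$ has mean at most $C\alpha\ell$ under this density. By (9),
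$$\mathbb E\operatorname{tr}(J\psi)^*Y(J\psi)\le\mathbb E\big[\lambda(Y)|J\psi|^2\big]\le\big(m(Y)+Cb(\ell^3+\alpha\ell)\big)\|\psi\|_2^2 .$$
Insert this bound for $Y^+$ and $Y^-$ into Lemma 8, and compare with (12). ∎

### Solving the recursion

Proposition 9 implies that, for all $r>0$,
$$U(r)\le\tfrac23U(r/2)+\tfrac13U(2r)+C(r+1)(\ell^3+\alpha\ell).\tag{15}$$
Start a random walk at $r_0=r$. At each step, halve it with probability $\frac23$ and double it with probability $\frac13$. Then
$$\mathbb Er_j=r,\qquad \mathbb E\sqrt{r_j}=(8/9)^{j/2}\sqrt r.$$
Take $N=\lceil C\ell\rceil$ with $C$ large. By (6), (7) and Markov's inequality,
$$\mathbb EU(r_N)\le C+2d\,\mathbb P(r_N>d^{-5})\le C+2d^{7/2}(8/9)^{N/2}\sqrt r\le C(r+1).$$
Iterating (15) $N$ times gives $U(r)\le C\ell(\ell^3+\alpha\ell)(r+1)$. Therefore
$$\Lambda\le C\ell^4+C\ell^{3/2}\sqrt\Lambda .$$
Since $\Lambda$ is finite, $\Lambda\le C\ell^4$. We have proved that
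$$m(W)\le g+C(r+1)\ell^4\quad\text{for every $r$-model }W.\tag{16}$$
This is the upper bound in (3).

## 7. The lower bound

**Step 1: a bounded substitute for $G$.** Write $G=A+\sum_iG_i$, where the $G_i$ are independent centered Gaussians with the covariances of the $Z_i$. Since $\|\mathbb EG_i^2\|\le R^2$, the Gaussian series bound [15] gives
$$\mathbb P(\|G_i\|>u)\le2d\,e^{-u^2/(2R^2)}.$$
Let $G_i'=G_i1_{\{\|G_i\|\le4R\sqrt\ell\}}$ and $G_i''=G_i-G_i'$. Both are centered, and their covariances add up to that of $G_i$. By Cauchy–Schwarz,
$$\mathbb E|G_i''|^2\le\sqrt3\,(2d)^{-7/2}\,\mathbb E|Z_i|^2\le d^{-2}\,\mathbb E|Z_i|^2.$$

Let $H_i$ be an independent Rademacher series with the covariance of $G_i''$, written in an orthonormal eigenbasis of that covariance. Then $|H_i|^2=\mathbb E|G_i''|^2\le R^2$. In this section put
$$Y_i=G_i'+H_i,\qquad Y=A+\sum_iY_i.$$
Each $Y_i$ has the covariance of $Z_i$, and $\|Y_i\|\le5R\sqrt\ell$. By (5), $\mathbb E|Y-G|^2\le4$, so $m(Y)\ge g-2$.

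**Step 2: setup.** Let $b=5R\sqrt\ell+1$ and $\eta=g-m(X)$. It suffices to show that $\eta<Kb\ell^{11/2}$ for a large universal $K$. Suppose the contrary. All constants below are independent of $K$.

Take the test polynomial with $x_0=m(X)$. Put
$$\Omega=\omega(\eta),\qquad\delta=\frac{\Omega}{\sqrt K\,\ell}.$$
Since $\eta\le2d\le L$, (10) gives $\Omega\ge\sqrt{\eta/(b\ell)}\ge\sqrt K\ell^{9/4}$. In particular $\delta\ge\ell$. Concavity, subadditivity and (10) give, for $y\ge0$,
$$\omega(\eta+y)-\Omega\le\Omega\min\Big\{\frac y\eta,\sqrt{\frac{2y}\eta}\Big\}\le\sqrt2\,\Omega\Big(\frac y\eta\Big)^{2/3}.\tag{17}$$

Let $f(x)=\operatorname{tr}p(x)^2=|p(x)|^2$ and $F(z_1,\dots,z_n)=f(A+\sum_iz_i)$. Define the scalar polynomial
$$u(\kappa,s)=\bigotimes_i\Big((1-s)\,\mathbb EM_{Z_i}^\kappa+s\,\mathbb EM_{Y_i}^\kappa\Big)F,\qquad u(1,s)=\sum_ju_js^j .$$
By (M3) and the equality of covariances, $u$ is a polynomial in $\kappa$ and $s\kappa$. By (M1), $u(1,1)=\mathbb Ef(Y)$.

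**Step 3: $u(1,1)$ is large.** By (9), $\lambda(Y)\ge x_0+\eta-Cb\ell^3$ with probability at least $\frac12$. For large $K$ we have $Cb\ell^3\le\eta$. Concavity of $\omega$ then gives
$$u(1,1)\ge\tfrac18\exp\big(2\Omega(1-Cb\ell^3/\eta)\big)\ge e^{2\Omega-C\delta}.\tag{18}$$

**Step 4: $u(1,1)$ is small.** Let $\kappa$ be real with $t=|\kappa|\ge1$, and let $s\in[0,1]$. By (M2), $u(\kappa,s)$ is a convex combination of the numbers $\|p(V_B)\|_2^2$, where now
$$V_B=A+\sum_{i\in B}\xi_i^\kappa Y_i+\sum_{i\notin B}\xi_i^\kappa Z_i .$$
By (16), $m(V_B)-x_0\le\eta+Ctb\ell^4$. Our assumption on $\eta$ gives $\Omega(b\ell^4/\eta)^{2/3}\le\delta$. Lemma 5 and (17) therefore yield
$$0\le u(\kappa,s)\le\exp\big(2\Omega+C\delta t^{2/3}+C\chi(t)\big).$$
Lemma 6, applied to $e^{-2\Omega}u$, gives
$$|u_j|\le2^{-j}e^{2\Omega+C\delta}.\tag{19}$$

On the other hand, $u_j$ is the expectation of the sum in Lemma 7, with $y_i=Z_i$ and $\nu_i=\operatorname{Law}(Y_i)-\operatorname{Law}(Z_i)$. Here $\tau\le4d^2$ by (5). Since $m(X)=x_0$, Lemma 5 and (10) give
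$$|u_j|\le(32k^4d^2)^j\,\Big\|\sup_{\|x-X\|\le2jb}|p(x)|\Big\|_2^2\le e^{C_2(j+1)\ell}\tag{20}$$
for a universal $C_2\ge1$.

Use (20) for $j\le\Omega/(C_2\ell)$ and (19) for larger $j$. Since $\Omega/\ell=\sqrt K\delta$,
$$u(1,1)\le e^{\Omega+C\ell}+e^{2\Omega+C\delta-c\Omega/\ell}\le e^{2\Omega+C\delta-c\sqrt K\delta}.$$
For large $K$ this contradicts (18). Hence
$$g-m(X)<Kb\ell^{11/2}\le C(R+1)\ell^6 .$$
This completes the proof of Theorem 1. ∎

## 8. Proofs of the corollaries

*Proof of Corollary 2.* Let $\gamma_1,\dots,\gamma_n$ be the random group elements. The nontrivial eigenvalues of the graph are those of the matrices
$$X_\pi=\sum_i\big(\pi(\gamma_i)+\pi(\gamma_i)^*\big),$$
where $\pi$ ranges over the nontrivial irreducible unitary representations. Let $d_\pi\ge D$ be the dimension of $\pi$. The summands are centered, and $R=2$.

Schur orthogonality gives $\sigma_*^2\le4n/d_\pi$. It also shows that the Gaussian model $G_\pi$ is a GOE, GUE or GSE matrix, according as $\pi$ is of real, complex or quaternionic type, scaled so that the semicircle has radius $2\sqrt{2n}$. The standard edge estimates for these ensembles [16] give
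$$\mathbb E\lambda(\pm G_\pi)\le2\sqrt{2n}+C\sqrt{n/d_\pi}.$$
Apply the upper bound in (3), and (4) with $t=\log(2N^2)$, to each $\pm X_\pi$. A union bound over these at most $2N$ matrices finishes the proof. ∎

*Proof of Corollary 3.* Unconditionally, $X^\circ$ has independent centered summands bounded by $BR$, and it has the same Gaussian model as $X$. Theorem 1 gives $\mathbb E|\lambda(X)-\lambda(X^\circ)|\le C(BR+\sigma_*)\ell^6$. Now apply the conditional Jensen inequality. ∎
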